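\documentclass[11pt,leqno]{amsart}
\usepackage{parskip}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[$p$-Harmonic Maps into Trees]{Regularity of $p$-Harmonic Maps into Trees with Applications to Optimal Partitions for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
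Let $1<p<\infty$. We prove that a map from an $n$-dimensional domain into an $\R$-tree which minimises the $p$-energy is locally Lipschitz, and that its derivative, a vector field defined up to sign, is H\"older continuous. Wherever the derivative is non-zero, the map is locally a $p$-harmonic function with values in a geodesic. The theory for $p=2$ rests on monotonicity formulas which have no known analogue for other exponents. Following an idea of Stanbury, we use a null Lagrangian identity for the derivative instead.

It follows that optimal partitions for the first eigenvalue of the $p$-Laplacian have Lipschitz eigenfunctions, and that an open dense part of their free boundary is a $C^2$ hypersurface. In the plane, we show that singular points are isolated, that the interfaces meet there at equal angles, and that the tangent map is unique. We also find the sharp H\"older exponent of the derivative.
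\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{$p$-Harmonic Maps into Trees}
Let $n\geq2$ and $1<p<\infty$, let $\Omega\subseteq\R^n$ be a domain, and let $(T,d)$ be a complete $\R$-tree. If $u\in W^{1,p}_\loc(\Omega;T)$, then the gradient of $d(u,q)$ depends on the point $q\in T$ only through its sign (Lemma \ref{lem:tree}). The \emph{derivative} $Du:=\pm D(d(u,q))$ is therefore a well-defined two-valued vector field. A \emph{competitor} for $u$ in a ball $B\Subset\Omega$ is a map $u'\in W^{1,p}(B;T)$ with $d(u,u')\in W^{1,p}_0(B)$. We call $u$ \emph{$p$-harmonic} if
$$
\int_B|Du|^p\leq\int_B|Du'|^p
$$
for all such $B$ and $u'$. The basic example of a target is the star $T_k$ formed by the $k$ non-negative coordinate half-axes of $\R^k$. A map into $T_k$ is a $k$-tuple of non-negative functions with disjoint positivity sets, so minimisers describe $k$ segregated phases and the free boundary between them.

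The case $p=2$ is well understood. Gromov and Schoen \cite{GS} and Sun \cite{Sun} proved that $u$ is Lipschitz, and that it maps locally into a geodesic away from a set of codimension two. The corresponding free boundary theory was developed in \cite{CTV,CL07,CL08,TT}, and finer results on the singular set appear in \cite{Alper,Dees,OV}. This theory depends on the monotonicity formulas of Almgren and of Alt, Caffarelli and Friedman, for which no substitute is known when $p\neq2$.

For $p\neq2$ and $T=\R$, the $C^{1,\alpha}$ regularity of $u$ is classical \cite{Ur,Ev,DiB,Tolk}. For a branching target, the strongest general result known to us is H\"older continuity of the map itself (see \cite{GX}, which treats non-positively curved targets). To our knowledge, the Lipschitz bound and the regularity of the interface have remained open even for three phases. Our main result extends the scalar theory to all trees.

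\begin{thm}\label{thm:main}
There are $\alpha\in(0,1]$ and $C<\infty$, depending only on $n$ and $p$, with the following property. Every $p$-harmonic map $u:\Omega\to T$ is locally Lipschitz, $Du$ is continuous, and for each ball $B_r\Subset\Omega$,
\begin{equation}\label{eq:main}
\sup_{B_{r/2}}|Du|+r^\alpha[Du]_{\alpha;B_{r/2}}\leq C\Bigl(\fint_{B_r}|Du|^p\Bigr)^{1/p}.
\end{equation}
Near each point at which $Du\neq0$, we have $u=\sigma\circ v$, where $\sigma$ is a unit speed geodesic of $T$ and $v$ is a real analytic $p$-harmonic function.
\end{thm}

For applications we need a version which tolerates perturbations. Let $g$ be a locally H\"older continuous Riemannian metric on $\Omega$, and put $E_g(u;B):=\int_B|Du|_g^p\,d\mathrm{vol}_g$. We call $u$ an \emph{almost minimiser} if there are $\Lambda\geq0$ and $r_0>0$ such that
\begin{equation}\label{eq:almost}
E_g(u;B)\leq E_g(u';B)+\Lambda\int_Bd(u,u')
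\end{equation}
for all competitors in balls $B\Subset\Omega$ of radius at most $r_0$. If $\Lambda=0$, we say that $u$ is $p$-harmonic with respect to $g$.

\begin{thm}\label{thm:almost}
An almost minimiser $u:\Omega\to T$ is locally Lipschitz, and $Du$ is locally H\"older continuous. Near each point at which $Du\neq0$, we have $u=\sigma\circ v$ for a unit speed geodesic $\sigma$ and a function $v$ with H\"older continuous gradient.
\end{thm}

In two dimensions we can also describe the zeros of $Du$. For an integer $m\geq1$, set
\begin{equation}\label{eq:beta}
\beta_m:=\frac{2}{\sqrt{(p-2)^2+4(p-1)(1+2/m)^2}-p}.
\end{equation}
These exponents increase with $m$. There is a function $Y_m\geq0$ on $\R^2$, homogeneous of degree $1+\beta_m$, which vanishes exactly on $m+2$ equally spaced rays and which, away from the origin, is locally the absolute value of a $p$-harmonic function without critical points. These are among the separable solutions in \cite{Ar}; we recall them in Section \ref{sec:plane}.

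\begin{thm}\label{thm:plane}
Let $n=2$, and let $u:\Omega\to T$ be non-constant and $p$-harmonic with respect to a smooth metric. Then the zeros of $Du$ are isolated. In isothermal coordinates centred at a zero, there are $m\geq1$ and a positive multiple $Y$ of a rotation of $Y_m$ such that
$$
r^{-\beta_m}Du(r\,\cdot)\to\pm DY\quad\text{in }C^1_\loc(\R^2\setminus\{0\})\text{ as }r\downarrow0.
$$
Consequently $Du$ is locally H\"older continuous with exponent $\min\{1,\beta_1\}$, where
$$
\beta_1=\frac{p+\sqrt{p^2+32p-32}}{16(p-1)}.
$$
The case $m=1$ occurs for a $p$-harmonic map into $T_3$, so this exponent is sharp.
\end{thm}

\begin{remark}\label{rem:main}
Some comments on the method and its scope are in order.
\begin{itemize}[leftmargin=2em]
\item[(a)] The starting point is due to Stanbury \cite{St}. He observed that a multi-valued Sobolev vector field whose curl and divergence vanish almost everywhere minimises the Dirichlet energy, because $\tr(DF\,DF)-(\dv F)^2$ is a null Lagrangian. No information about the branch set is needed. The almost everywhere equations and the multi-valued Stokes formula in that argument come from Luchese \cite{Lu1}; see also \cite{Lu2}. The H\"older estimates for nonlinear equations in \cite{St} are perturbative: they assume that the derivative is small or continuous.
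\item[(b)] Neither assumption is available here, and the equation is degenerate. We polarise the null Lagrangian and pair $|Du|^{p-2}Du$ with an arbitrary odd function of $Du$. The result can be integrated by parts in two ways. One gives subsolutions. The other shows that no small branch set can hide in a region where $Du$ is nearly a non-zero constant. Together they drive the dichotomy of Evans \cite{Ev} and DiBenedetto \cite{DiB}.
\item[(c)] For $n\geq3$ we do \emph{not} estimate the size of $\{Du=0\}$. Already for $T=\R$, showing that this set has no interior when $u$ is non-constant is the unique continuation problem for the $p$-Laplacian, which we do not address.
\item[(d)] We have $\beta_1\leq1$ exactly when $p\geq9/7$. Also $\beta_1=1/2$ for $p=2$, and $\beta_1\to1/8$ as $p\to\infty$. For $T=\R$ only even $m$ occur, and $\beta_2$ is the exponent of Iwaniec and Manfredi \cite{IM}. Our planar argument adapts their hodograph method and the quasiregularity of the gradient discovered in \cite{BI}.
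\end{itemize}
\end{remark}

\subsection{Applications to Optimal Partitions}
Let $\Omega$ be bounded and let $k\geq2$. Write $\lambda_p(\omega)$ for the first Dirichlet eigenvalue of the $p$-Laplacian $\Delta_p$ on an open set $\omega$. The optimal partition problem, studied for $p=2$ by Caffarelli and Lin \cite{CL07}, is
\begin{equation}\label{eq:OP}
\inf\Bigl\{\sum_{i=1}^k\lambda_p(\Omega_i):\Omega_1,\dots,\Omega_k\subseteq\Omega\text{ non-empty, open and pairwise disjoint}\Bigr\}.
\end{equation}
Its relaxation, which has a minimiser by the direct method, is
\begin{equation}\label{eq:relaxed}
\min\Bigl\{\sum_{i=1}^k\int_\Omega|Du_i|^p:0\leq u_i\in W^{1,p}_0(\Omega),\ \int_\Omega u_i^p=1,\ u_iu_j=0\text{ for }i\neq j\Bigr\}.
\end{equation}

\begin{thm}\label{thm:OP}
Let $u=(u_1,\dots,u_k)$ minimise \eqref{eq:relaxed}. Then:
\begin{enumerate}
\item $u$ is locally Lipschitz in $\Omega$, and $Du$ is locally H\"older continuous.
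\item The sets $\Omega_i:=\{u_i>0\}$ solve \eqref{eq:OP}, and the two problems have the same value.
\item The set $\{u=0,\ Du\neq0\}$ is a $C^2$ hypersurface, which is open and dense in the free boundary $\Omega\cap\bigcup_i\partial\Omega_i$. Near each of its points exactly two phases $u_i,u_j$ are present, and $u_i-u_j$ is of class $C^2$.
\end{enumerate}
\end{thm}

By (2), the first eigenfunctions of any solution of \eqref{eq:OP} minimise \eqref{eq:relaxed}. In the plane we obtain the whole interior structure of the partition.

\begin{thm}\label{thm:OPplane}
Let $n=2$ and let $u$ minimise \eqref{eq:relaxed}. Then $\{u=0,\ Du=0\}$ is discrete in $\Omega$. Near each of its points, $\{u=0\}$ consists of $m+2\geq3$ arcs of class $C^1$ which meet at equal angles, and $u$ vanishes to order exactly $1+\beta_m$.
\end{thm}

The same proof applies to all planar eigenfunctions. In particular they cannot vanish on an open set, a property which is a hypothesis in the version of Courant's nodal domain theorem in \cite{DR}.

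\begin{cor}\label{cor:eigen}
Let $v\not\equiv0$ be a weak solution of $-\Delta_pv=\lambda|v|^{p-2}v$ in a planar domain. Then the conclusions of Theorem \ref{thm:OPplane} hold with $v$ in place of $u$.
\end{cor}

Section \ref{sec:thin} contains a further application, to the thin obstacle problem for the $p$-Laplacian.

\subsection{Preliminaries}\label{sec:prelim}
Let $\CP:=\R^n/\{\pm1\}$, with the metric $\G(\pm\xi,\pm\xi'):=\min\{|\xi-\xi'|,|\xi+\xi'|\}$. The map $\iota(\pm\xi):=\xi\otimes\xi/|\xi|$ is a bi-Lipschitz embedding of $\CP$, and a smooth embedding away from $0$. We write $F\in W^{1,s}(\Omega;\CP)$ if $\iota(F)\in W^{1,s}$. Even Lipschitz functions of such an $F$ lie in $W^{1,s}_\loc$.

Sobolev functions are $L^1$-differentiable almost everywhere \cite[Chapter 6]{EG}. Hence for a.e.\ $x_0\in\{F\neq0\}$ there is an affine vector field $\Gamma$, unique up to sign, such that
\begin{equation}\label{eq:L1diff}
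\fint_{B_r(x_0)}\G(F,\pm\Gamma)=o(r).
\end{equation}
This defines the pair $(F,DF)(x_0):=(\Gamma,D\Gamma)(x_0)$ up to a common sign, and the usual chain rule holds. Any expression which is even in this pair is single-valued. Expressions involving $DF$ are taken to be zero on $\{F=0\}$.

Put $h(\xi):=|\xi|^{(p-2)/2}\xi$. Given a two-valued field $G$, we always write
$$
H:=h(G)\quad\text{and}\quad V:=|G|^{p-2}G.
$$
We use the standard facts that $|h(\xi)-h(\xi')|^2$ is comparable to $(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2$, and that
\begin{equation}\label{eq:convex}
\tfrac12|\xi|^p+\tfrac12|\xi'|^p-\bigl|\tfrac12(\xi+\xi')\bigr|^p\geq c\,|h(\xi)-h(\xi')|^2.
\end{equation}

A measurable map $u:\Omega\to T$ with separable image belongs to $W^{1,p}(\Omega;T)$ if the functions $d(u,q)$, $q\in T$, lie in $W^{1,p}(\Omega)$ and their gradients have a common majorant in $L^p$. This is Reshetnyak's definition \cite{Re}; compare \cite{KS}. The next two lemmas are proved in Appendix \ref{app:tree}.

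\begin{lem}\label{lem:tree}
Let $u,u'\in W^{1,p}(\Omega;T)$, and let $\bar u(x)$ be the midpoint of the segment $[u(x),u'(x)]$.
\begin{enumerate}
\item For all $q,q'\in T$, we have $D(d(u,q))=\pm D(d(u,q'))$ almost everywhere.
\item We have $\bar u\in W^{1,p}(\Omega;T)$ and $d(u,u')\in W^{1,p}(\Omega)$. At almost every point there are vectors $\xi,\xi'$ with
$$
Du=\pm\xi,\quad Du'=\pm\xi',\quad D\bar u=\pm\tfrac12(\xi+\xi'),\quad D(d(u,u'))=\xi'-\xi.
$$
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:replace}
Let $B$ be a ball and $u\in W^{1,p}(B;T)$. There is a unique competitor $u'$ for $u$ of least energy, and
\begin{equation}\label{eq:replace}
\int_B\G(h(Du),h(Du'))^2\leq C(p)\int_B\bigl(|Du|^p-|Du'|^p\bigr).
\end{equation}
\end{lem}

\section{Two-Valued $p$-Harmonic Fields}\label{sec:fields}
We call $G:\Omega\to\CP$ a \emph{$p$-harmonic field} if $H\in W^{1,2}_\loc(\Omega;\CP)$ and
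\begin{equation}\label{eq:system}
D_iG_j=D_jG_i\quad\text{and}\quad\dv V=0\quad\text{a.e.\ on }\{G\neq0\}.
\end{equation}
Here $DG$ and $DV$ are obtained from $DH$ by the chain rule, so that $|DH|^2$ is comparable to $|G|^{p-2}|DG|^2$. Nothing is assumed about the set on which $G$ branches. In this section, constants depend only on $n$ and $p$.

\begin{thm}\label{thm:field}
A $p$-harmonic field $G$ has a continuous representative, and \eqref{eq:main} holds with $G$ in place of $Du$.
\end{thm}

The proof rests on the following null Lagrangian identity. Repeated indices are summed.

\begin{lem}\label{lem:null}
Suppose $H\in W^{1,2}_\loc(\Omega;\CP)$. Let $\Phi:\R^n\to\R^n$ be odd, Lipschitz and $C^1$, and put
$$
P:=\Phi(G),\qquad N:=D_jV_i\,D_iP_j-\dv V\,\dv P.
$$
Then for every $\eta\in C^\infty_c(\Omega)$,
\begin{align}
\int\eta N&=-\int D_i\eta\,(P_jD_jV_i-P_i\dv V),\label{eq:nullA}\\
\int\eta N&=-\int D_i\eta\,(V_jD_jP_i-V_i\dv P).\label{eq:nullB}
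\end{align}
\end{lem}
\begin{proof}
For smooth single-valued fields $V$ and $P$, each bracket has divergence $N$. By mollification, both identities hold for single-valued fields in $W^{1,2}_\loc$.

In our setting the identities are linear in $\Phi$, and
$$
|DV||DP|\leq C\,\mathrm{Lip}(\Phi)|DH|^2,\qquad|P||DV|+|V||DP|\leq C\,\mathrm{Lip}(\Phi)|H||DH|.
$$
Multiply $\Phi$ by radial cut-off functions $\chi$ for which $|\xi||D\chi(\xi)|$ is uniformly bounded. By dominated convergence, we may assume that $\Phi$ has compact support in $\R^n\setminus\{0\}$. Using an even partition of unity, we may further assume that it is supported in $U\cup(-U)$, where $U$ is a ball with $0\notin\overline U$.

Let $\widetilde\Phi$ be the even map which equals $\Phi$ on $U$ and vanishes off $U\cup(-U)$. Let $\widetilde A$ be an even smooth map, compactly supported in $\R^n\setminus\{0\}$, which equals $|\xi|^{p-2}\xi$ on $U$. Then $\widetilde A(G)$ and $\widetilde\Phi(G)$ are single-valued fields in $W^{1,2}_\loc$. Substituting them for $V$ and $P$ changes none of the integrands, since these are bilinear and both factors change sign on $-U$.
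\end{proof}

We shall apply the lemma with $\Phi(\xi)=\kappa(|h(\xi)|)\xi$ and with $\Phi(\xi)=\tau(\xi\cdot e)e$, where $\kappa$ and $\tau$ are continuous, piecewise $C^1$ and vanish near $0$. This is justified by mollifying $\kappa$ and $\tau$, because the gradient of a Sobolev function vanishes almost everywhere on each level set.

For the rest of the section, let $G$ be a $p$-harmonic field, and put
$$
\ba:=|G|^{p-2}\bigl(I+(p-2)|G|^{-2}G\otimes G\bigr).
$$
The eigenvalues of $\ba$ are $|G|^{p-2}$ and $(p-1)|G|^{p-2}$. The symmetry of $DG$ gives $D_jV=\ba DG_j$. Since $\dv V=0$, we obtain
\begin{equation}\label{eq:N}
N=\ba DG_j\cdot DP_j,\qquad\int\eta N=-\int P_j\,\ba DG_j\cdot D\eta.
\end{equation}

\begin{lem}\label{lem:sup}
For each ball $B_r\Subset\Omega$ we have $\sup_{B_{r/2}}|G|^p\leq C\fint_{B_r}|G|^p$.
\end{lem}
\begin{proof}
Let $y:=|H|$ and $\ell>0$, and take $P=\kappa(y)G$ with $\kappa(y):=(1-\ell/y)_+$. Note that $G_j\,\ba DG_j=\frac2p\,y\,|G|^{2-p}\ba Dy$. On $\{y>\ell\}$ we have $\kappa+y\kappa'=1$, and hence
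$$
N\geq c\,\kappa|DH|^2+c\,y\kappa'|Dy|^2\geq c|Dy|^2,\qquad|P_j\,\ba DG_j|\leq C(y-\ell)|Dy|.
$$
Using \eqref{eq:N} with $\eta^2$ in place of $\eta$ gives
$$
\int\eta^2|D(y-\ell)_+|^2\leq C\int|D\eta|^2(y-\ell)_+^2.
$$
Thus $y$ belongs to the De Giorgi class, and the claim is the local boundedness estimate for that class \cite[Chapter 7]{Giu}.
\end{proof}

\begin{lem}\label{lem:dichotomy}
There is $\theta\in[1/2,1)$ such that if $|G|\leq1$ in $B_1$, then either $|G|\leq\theta$ in $B_{1/2}$, or $G$ is Lipschitz in $B_{1/4}$ with constant at most $C$.
\end{lem}
\begin{proof}
Fix a unit vector $e$ and put $z:=|G\cdot e|$. Take $P=\tau(G\cdot e)e$, with $\tau$ odd and non-decreasing. Then $N=\tau'(z)\,\ba Dz\cdot Dz\geq0$. On $\{z\geq1/4\}$ the matrix $\ba$ is uniformly elliptic.

We first use \eqref{eq:nullB}, whose bracket is bounded by $2\tau'(z)|V||Dz|$. Choose $\tau'$ on $(0,\infty)$ to be the indicator function of an interval $(\ell',\ell)\subseteq(1/4,1/2)$. Replacing $\eta$ by $\eta^2$ and applying the Cauchy--Schwarz inequality, we get
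\begin{equation}\label{eq:sublevel}
\int_{\{\ell'<z<\ell\}}\eta^2|Dz|^2\leq C\int_{\{z<\ell\}}|D\eta|^2.
\end{equation}
For $j\geq0$ set $\ell_j:=\frac14+2^{-j-2}$, $r_j:=\frac12+2^{-j-1}$ and $A_j:=|\{z<\ell_j\}\cap B_{r_j}|$. Let $\eta_j$ be a standard cut-off between $B_{r_{j+1}}$ and $B_{r_j}$, and let $z_j:=\min\{(\ell_j-z)_+,\ell_j-\ell_{j+1}\}$. By the $W^{1,1}$ Sobolev inequality and \eqref{eq:sublevel},
$$
(\ell_j-\ell_{j+1})A_{j+1}^{(n-1)/n}\leq C\int|D(\eta_jz_j)|\leq C2^jA_j.
$$
Hence $A_{j+1}\leq C^{j+1}A_j^{n/(n-1)}$. There is therefore $\eps_0>0$ such that $A_0\leq\eps_0$ forces $A_j\to0$, that is, $z\geq1/4$ almost everywhere in $B_{1/2}$.

Suppose that $A_0\leq\eps_0$ for some $e$. Choosing the sign for which $G\cdot e>0$ then makes $G$ a single-valued $W^{1,2}$ field on $B_{1/2}$. By \eqref{eq:system}, it is the gradient of a $p$-harmonic function $v\in W^{2,2}$ with $1/4\leq|Dv|\leq1$. The De Giorgi--Nash and Schauder estimates give $|D^2v|\leq C$ in $B_{1/4}$, which is the second alternative.

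Suppose instead that $A_0>\eps_0$ for every $e$. Now use \eqref{eq:N}, and let $\tau$ increase on $(0,\infty)$ to the indicator function of $(1/2,\infty)$. This gives
$$
\int\ba D(z-\tfrac12)_+\cdot D\eta\leq0\quad\text{for all }\eta\geq0.
$$
After redefining $\ba:=I$ on $\{z\leq1/2\}$, we see that $\frac12-(z-\frac12)_+$ is a non-negative supersolution of a uniformly elliptic equation. It equals $\frac12$ on a set of measure at least $\eps_0$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, $z\leq\theta$ in $B_{1/2}$ for some $\theta<1$ independent of $e$. Letting $e$ range over a countable dense set yields the first alternative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
The class of $p$-harmonic fields is invariant under translations, dilations and multiplication by constants. By Lemma \ref{lem:sup} and a covering argument, it is enough to show that $|G|\leq1$ in $B_1$ implies that the essential oscillation of $G$ in $B_r$ is at most $Cr^\alpha$.

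Define $\alpha\in(0,1]$ by $2^{-\alpha}=\theta$, and apply Lemma \ref{lem:dichotomy} to $\theta^{-j}G(2^{-j}\,\cdot)$ for $j=0,1,\dots$ in turn. Let $J\leq\infty$ be the first index at which the first alternative fails. Then $|G|\leq\theta^j$ in $B_{2^{-j}}$ for all $j\leq J$, which proves the claim for $r\geq2^{-J-2}$. For smaller $r$, the second alternative bounds the oscillation by $C\theta^J2^Jr\leq Cr^\alpha$.
\end{proof}

\section{Proofs of the Main Theorems}
\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:almost}}
The link with Section \ref{sec:fields} is the next proposition. Its first step uses domain variations in place of difference quotients, in the spirit of Savar\'e \cite{Sav}.

\begin{prop}\label{prop:field}
If $u:\Omega\to T$ is $p$-harmonic, then $G:=Du$ is a $p$-harmonic field.
\end{prop}
\begin{proof}
\textbf{Step 1: Sobolev regularity.} Let $B\Subset\Omega$ be a ball, let $X\in C^\infty_c(B;\R^n)$, and put $u_t(x):=u(x+tX(x))$. Changing variables gives $\int_B|Du_t|^p=\int_B|M_tG|^pJ_t$, where the matrix $M_t$ and the Jacobian $J_t$ are smooth in $(t,x)$, with $M_0=I$ and $J_0=1$. For small $t$, the first two $t$-derivatives of this integrand are bounded by a multiple of $|G|^p$. Since $t=0$ is a minimum, we obtain
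\begin{equation}\label{eq:inner}
\int_B(|Du_t|^p-|Du|^p)=O(t^2)\quad\text{and}\quad\int(pV_iG_j-|G|^p\delta_{ij})D_iX_j=0.
\end{equation}
The competitor of least energy for $u_t$ is $u$. So \eqref{eq:replace} gives $\int_B\G(h(Du_t),H)^2=O(t^2)$. If $X$ equals a constant $e$ on a smaller ball, then $h(Du_t)=H(\cdot+te)$ there. The difference quotients of $\iota(H)$ are thus locally bounded in $L^2$, and $H\in W^{1,2}_\loc$.

\textbf{Step 2: The divergence.} The tensor in \eqref{eq:inner} equals $|H|(p\,\iota(H)-|H|I)$, so it lies in $W^{1,1}_\loc$. Its divergence therefore vanishes almost everywhere:
$$
(\dv V)G_j+V_i(D_iG_j-D_jG_i)=0.
$$
Multiplying by $G_j$ shows that $\dv V=0$ on $\{G\neq0\}$. It follows that the two-form $dG$ satisfies $dG(G,\cdot)=0$. We still have to prove that $dG$ vanishes on $G^\perp$.

\textbf{Step 3: The curl.} For a.e.\ $x_0\in\{G\neq0\}$ there is a smooth field $\Gamma$ near $x_0$ for which \eqref{eq:L1diff} holds with $F=G$. For $p\leq2$, this is because $\iota(G)=|H|^{2/p-1}\iota(H)$ lies in $W^{1,p}_\loc$, by H\"older's inequality. For $p>2$, it follows from \eqref{eq:L1diff} for $H$, because $h^{-1}$ is smooth away from $0$ and has at most linear growth.

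Fix $q\in T$ and put $v:=d(u,q)$. We may assume that $x_0$ is a Lebesgue point of $Dv$, and that $Dv(x_0)=\Gamma(x_0)$. Given two vectors orthogonal to $\Gamma(x_0)$, extend them to smooth fields $X,X'$ orthogonal to $\Gamma$ near $x_0$. Let $\eta_r$ be a standard mollifier supported in $B_r(x_0)$. The field with components $D_i(\eta_r(X_iX'_j-X'_iX_j))$ is divergence free and compactly supported, so
$$
\int\eta_r[X,X']\cdot Dv=\int\dv(\eta_rX')\,X\cdot Dv-\int\dv(\eta_rX)\,X'\cdot Dv.
$$
Since $\pm Dv=G$, we have $|X\cdot Dv|+|X'\cdot Dv|\leq C\G(G,\pm\Gamma)$. The two divergences are $O(r^{-n-1})$, so the right-hand side tends to zero by \eqref{eq:L1diff}. Hence $d\Gamma(X,X')=-\Gamma\cdot[X,X']=0$ at $x_0$.
\end{proof}

Proposition \ref{prop:field} and Theorem \ref{thm:field} prove \eqref{eq:main}. In particular the functions $d(u,q)$ are locally Lipschitz, uniformly in $q$, and hence so is $u$. We use only this part of Theorem \ref{thm:main} in the next proof.

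\begin{proof}[Proof of Theorem \ref{thm:almost}]
We work in a relatively compact subdomain, on which $g$ is H\"older with exponent $\gamma\in(0,1]$. Constants may now depend on $u$, $g$ and $\Lambda$.

\textbf{Step 1: Continuity of the derivative.} Let $B_r=B_r(x_0)$ be small, and let $u'$ be the competitor of least energy for the constant metric $g_0:=g(x_0)$. After a linear change of variables, \eqref{eq:main} and \eqref{eq:replace} apply to $u'$, with uniform constants. Put $H:=h(Du)$, $H':=h(Du')$ and $I(r):=\int_{B_r}(1+|H|^2)$.

The Poincar\'e inequality gives $\int_{B_r}d(u,u')\leq CrI(r)$. Also $E_g=(1+O(r^\gamma))E_{g_0}$ on $B_r$. Thus \eqref{eq:almost} and \eqref{eq:replace} imply
$$
\int_{B_r}\G(H,H')^2\leq Cr^\gamma I(r).
$$
Let $\alpha':=\alpha\min\{1,p/2\}$. Combining this with \eqref{eq:main} for $u'$, we find for $\rho\leq r/2$ that
\begin{gather*}
I(\rho)\leq C\bigl((\rho/r)^n+r^\gamma\bigr)I(r),\\
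\fint_{B_\rho}\G(H,H'(x_0))^2\leq C\bigl((\rho/r)^{2\alpha'}+(r/\rho)^nr^\gamma\bigr)r^{-n}I(r).
\end{gather*}
Iterating the first inequality gives $I(r)\leq C_\eps r^{n-\eps}$ for every $\eps>0$. Take $\rho=r^{1+\gamma/(2n)}$ in the second, with $\eps$ small. Its right-hand side is then bounded by a positive power of $\rho$. By Campanato's theorem, $\iota(H)$ is H\"older continuous. Hence $Du$ is locally H\"older continuous, and $u$ is locally Lipschitz.

\textbf{Step 2: Injectivity on lines.} Suppose $Du(x_0)=\pm\xi\neq0$, and put $e:=\xi/|\xi|$. We claim that $u(x)\neq u(x+te)$ whenever $|x-x_0|$ and $t>0$ are small.

Fix a large number $K$, and suppose that $u(x)=u(x+te)=q$. Consider the flat cylinder
$$
Z:=\{x+se+y:0<s<t,\ y\perp e,\ |y|<Kt\}.
$$
If $|x-x_0|$ and $t$ are small in terms of $K$, then the component of $Du$ orthogonal to $e$ has length at most $K^{-2}$ on $Z$. Consequently $d(u,q)\leq t/K+C\min\{s,t-s\}$ on $Z$. Define
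$$
\vartheta:=\max\bigl\{0,\ 1-K\min\{s,t-s\}/t,\ 1-K+|y|/t\bigr\},
$$
which equals $1$ on $\partial Z$. In $Z$, let $u'$ be the point of $[q,u]$ at distance $\vartheta\,d(u,q)$ from $q$, and let $u':=u$ elsewhere.

On $Z$ we have $|Du'|\leq C(\vartheta+d(u,q)|D\vartheta|)\leq C$, with $C$ independent of $K$. Moreover $u'=q$ on $Z$ outside a set of measure at most $C|Z|/K$. For large $K$, replacing $u$ by $u'$ thus lowers the energy by at least $c|Z|$. But $\int d(u,u')\leq Ct|Z|$, so this contradicts \eqref{eq:almost} when $t$ is small.

\textbf{Step 3: A single geodesic.} An injective path in a tree traces out a geodesic. Since $|D_e\,d(u,q)|\geq c$ almost everywhere near $x_0$, Step 2 shows that $d(u(x),u(x+te))\geq ct$. This holds first along almost every line, and then along every line by continuity.

Fix a small $\rho>0$, and write $a_x:=u(x-\rho e)$ and $b_x:=u(x+\rho e)$. For $x$ near $x_0$, the point $u(x)$ lies in
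$$
[a_x,b_x]\subseteq[a_x,a_{x_0}]\cup[a_{x_0},b_{x_0}]\cup[b_{x_0},b_x],
$$
at distance at least $c\rho$ from $a_x$ and $b_x$. The first and last segments on the right have length at most $C|x-x_0|$. So $u(x)\in[a_{x_0},b_{x_0}]$ for $x$ close to $x_0$.

We can therefore write $u=\sigma\circ v$, with $v$ Lipschitz and $\pm Dv=Du$. The function $v$ is strictly monotone on lines parallel to $e$. By continuity, the sense of monotonicity is the same on all of them. Thus $Dv$ is a continuous selection of $Du$ near $x_0$, and is H\"older continuous.
\end{proof}

If $\Lambda=0$, comparison with $\sigma\circ(v+t\eta)$ shows that $v$ is $p$-harmonic with respect to $g$. Since $Dv\neq0$, it is smooth when $g$ is smooth and analytic when $g$ is Euclidean. This gives the remaining assertion of Theorem \ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:OP}}\label{sec:OP}
Regard $u$ as a map into $T_k$. Then $|Du|^p=\sum_i|Du_i|^p$, and $d(u,u')=\sum_i|u_i-u_i'|$. Put $\lambda_i:=\int|Du_i|^p$. The variations $u_i+t(u_i-\ell)_+$ are admissible after normalisation, and they give
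$$
\int|D(u_i-\ell)_+|^p=\lambda_i\int u_i^{p-1}(u_i-\ell)_+\quad\text{for all }\ell>0.
$$
This is the identity from which the boundedness of eigenfunctions is derived \cite{Lind}, so $u_i\leq M$ for some $M$.

Let $u'$ be a competitor in a small ball $B$, extended by $u$, whose energy does not exceed that of $u$. Then $\int(u_i')^p\geq1-\eps$ for each $i$, where
$$
\eps:=pM^{p-1}\sum_j\int_B(u_j-u_j')_+\leq C\min\Bigl\{|B|,\int_Bd(u,u')\Bigr\}.
$$
If $B$ is small enough that $\eps\leq1/2$, normalising the $u_i'$ gives $\int_\Omega|Du|^p\leq(1+2\eps)\int_\Omega|Du'|^p$. This implies \eqref{eq:almost}, so (1) follows from Theorem \ref{thm:almost}.

The sets $\Omega_i$ are now open, and $u_i\in W^{1,p}_0(\Omega_i)$. Hence $\lambda_p(\Omega_i)\leq\lambda_i$. The value of \eqref{eq:relaxed} is clearly at most that of \eqref{eq:OP}, so (2) holds. In particular $-\Delta_pu_i=\lambda_iu_i^{p-1}$ in $\Omega_i$.

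Near a point where $u=0$ and $Du\neq0$, Theorem \ref{thm:almost} shows that only two phases $u_i,u_j$ are present, and that $v:=u_i-u_j$ has a non-vanishing H\"older continuous gradient. The equation
\begin{equation}\label{eq:twophase}
-\Delta_pv=\lambda_iv_+^{p-1}-\lambda_jv_-^{p-1}
\end{equation}
holds on both sides of the $C^1$ hypersurface $\{v=0\}$. It holds weakly across it because $Dv$ is continuous. The right-hand side is H\"older continuous, so $v\in C^2$ by Schauder theory.

Finally, let $x_0\in\Omega\cap\partial\Omega_i$, and choose $x\in\Omega_i$ close to $x_0$. The largest ball in $\Omega_i$ centred at $x$ touches $\partial\Omega_i$ at a point $x_1$ close to $x_0$. By the Hopf lemma for the $p$-Laplacian \cite{Va}, $u_i$ grows linearly from $x_1$. Since $|Du|$ is continuous, $Du(x_1)\neq0$. This proves (3).\qed

\subsection{Proofs of Theorems \ref{thm:plane} and \ref{thm:OPplane} and Corollary \ref{cor:eigen}}\label{sec:plane}
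Identify $\R^2$ with $\C$. We begin by recalling the hodograph transform. Suppose that $v\in C^2$, with $Dv\neq0$ and $\det D^2v\neq0$. Write $Dv=e^{t+i\theta}$ and use $(t,\theta)$ as coordinates. The Legendre transform $\psi:=x\cdot Dv-v$ has gradient $x$ and Hessian $(D^2v)^{-1}$ in the variable $Dv$. In the coordinates $(t,\theta)$ this reads
\begin{equation}\label{eq:hodograph}
x=e^{-t+i\theta}(\psi_t+i\psi_\theta),\qquad
L\psi:=\psi_{tt}+(p-2)\psi_t+(p-1)\psi_{\theta\theta}=\frac{|Dv|^{4-p}\Delta_pv}{\det D^2v}.
\end{equation}

For $\nu>1$, the equation $s(s-1)=(p-1)(\nu^2-s)$ has one negative root and one root $s(\nu)\in(1,\nu^2)$. With $s=s(\nu)$, the function $\psi=e^{st}\cos\nu\theta$ solves $L\psi=0$, and corresponds to
\begin{equation}\label{eq:model}
x=e^{(s-1)t+i\theta}(s\cos\nu\theta-i\nu\sin\nu\theta),\qquad v=(s-1)e^{st}\cos\nu\theta.
\end{equation}
Since $1<s<\nu^2$, the argument of $x$ is a function of $\theta$ with negative derivative. It changes by $\pi/\nu-\pi$ whenever $\theta$ increases by $\pi/\nu$. If $\nu=1+2/m$, then $x$ turns once around the origin as $\theta$ increases by $m\pi$, and consecutive zeros of $v$ are at angle $2\pi/(m+2)$. We define $Y_m:=|v|$. Its gradient is homogeneous of degree $1/(s-1)=\beta_m$.

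All three results will be deduced from one proposition, under the following assumption.

\textbf{Hypothesis $(\dagger)$:} $G:\Omega\to\CP$ is continuous on a planar domain, and $w\geq0$ is locally Lipschitz with $|Dw|\leq|G|$. Near each point of $\{G\neq0\}$ we have $G=\pm Dv$ with $v\in C^2$. Moreover, one of the following holds throughout $\Omega$:
\begin{itemize}
\item[(A)] $w\equiv0$, and $-\Delta_pv=b\cdot|Dv|^{p-2}Dv$ for a fixed smooth vector field $b$;
\item[(B)] $|v|=w$, and $-\Delta_pv=\lambda|v|^{p-2}v$ for a fixed bounded function $\lambda$ which is locally constant on $\{w>0\}$.
\end{itemize}

\begin{prop}\label{prop:plane}
Assume $(\dagger)$, and that $G(0)=0$ and $w(0)=0$. Then either $G$ and $w$ vanish near $0$, or there are $m\geq1$ and a positive multiple $Y$ of a rotation of $Y_m$ such that $r^{-\beta_m}G(r\,\cdot)\to\pm DY$ in $C^1_\loc(\R^2\setminus\{0\})$.
\end{prop}
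\begin{proof}
We work in a small disc about $0$. Consider the continuous single-valued function $\phi:=\overline V^2/|V|$, extended by zero, and put $f:=|V|+w^{p-1}$.

\textbf{Step 1: A Beltrami equation.} On $\{G\neq0\}$ we have $|\dv V|\leq Cf$ and $DV=\ba D^2v$. Since $\ba$ is positive definite with bounded eccentricity, and $D^2v$ is symmetric,
$$
-2\det DV=\tr(DV\,DV)-(\dv V)^2\geq c|DV|^2-Cf^2
$$
(compare \cite{CM}). The map $\xi\mapsto\bar\xi^2/|\xi|$ reverses orientation and has singular values $1$ and $2$. Hence
\begin{equation}\label{eq:distortion}
|D\phi|^2\leq K\det D\phi+Cf^2\quad\text{on }\{\phi\neq0\}.
\end{equation}
Let $\kappa:=(1-\eps/|\phi|)_+$. The function $\kappa\phi$ is locally Lipschitz, with $|D(\kappa\phi)|\leq|D\phi|$ and $\det D(\kappa\phi)=\kappa\det D\phi$. The determinant is a null Lagrangian, so for any cut-off $\eta\geq0$,
$$
\int\eta^2\kappa\det D\phi\leq C\int\eta|D\eta|\,\kappa|\phi||D\phi|.
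$$
With \eqref{eq:distortion}, this bounds $\int\eta^2\kappa|D\phi|^2$ independently of $\eps$. Letting $\eps\downarrow0$ shows that $\phi\in W^{1,2}_\loc$. Now \eqref{eq:distortion} gives $|\bar\partial\phi-\mu\,\partial\phi|\leq Cf$ almost everywhere, for some measurable $\mu$ with $\|\mu\|_\infty<1$.

Extend $\mu$ by zero, and let $\chi$ be a quasiconformal homeomorphism of $\C$ with $\bar\partial\chi=\mu\,\partial\chi$ and $\chi(0)=0$. We refer to \cite{AIM} for the standard properties of such maps. The function $\Psi:=\phi\circ\chi^{-1}$ is continuous and lies in $W^{1,2}_\loc$, and
$$
|\bar\partial\Psi|\leq C|D\chi^{-1}|\,f\circ\chi^{-1}.
$$
Moreover $D\chi^{-1}\in L^q_\loc$ for some $q>2$.

Put $M(r):=\sup_{B_r}|\Psi|$. The quasidiscs $\chi^{-1}(B_r)$ are uniform domains, with a constant independent of $r$ \cite{MS}. In particular, any point $x$ of one of them is joined to $0$ within it by a path of length at most $C|x|$. Integrating $|Dw|\leq|G|$ along this path gives
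\begin{equation}\label{eq:w}
w(x)^{p-1}\leq C|x|^{p-1}M(|\chi(x)|).
\end{equation}
We conclude that $|\bar\partial\Psi(\zeta)|\leq\omega(\zeta)M(|\zeta|)$ near $0$, for some $\omega\in L^q$.

\textbf{Step 2: The order of vanishing.} We follow Hartman and Wintner \cite{HW}. Decreasing $q$ if necessary, assume that $\delta:=1-2/q$ is irrational. Choose $R$ so small that $\frac1\pi\int_{B_R}\omega(\zeta')|\zeta'-\zeta|^{-1}\,d\zeta'\leq\frac14$ for all $\zeta$. For integers $m\geq0$, put $\Psi_m:=\zeta^{-m}\Psi$ and $S_m:=\sup_{B_R\setminus\{0\}}|\Psi_m|$.

Suppose $S_m<\infty$. Then $|\bar\partial\Psi_m|\leq S_m\omega$ away from the origin. The Cauchy transform $\mathcal C$ of $\bar\partial\Psi_m$ over $B_R$ is continuous and bounded by $S_m/4$. The difference $\Psi_m-\mathcal C$ is bounded and holomorphic off the origin, so it extends holomorphically to $B_R$. By the maximum principle, $S_m\leq2R^{-m}M(R)$. If this holds for every $m$, then $\Psi\equiv0$ in $B_R$, and we are in the first case of the proposition.

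Otherwise, let $m$ be the largest integer with $S_m<\infty$. We claim that $\Psi_m(0)\neq0$. Suppose not, and suppose that $|\Psi_m|\leq C|\zeta|^a$ for some $a\in[0,1)\cap\delta\Z$; this holds for $a=0$. Then $M(r)\leq Cr^{m+a}$, and H\"older's inequality gives
$$
|\Psi_m(\zeta)|\leq C|\zeta|+C|\zeta|\int_{B_R}\frac{\omega(\zeta')|\zeta'|^a}{|\zeta'||\zeta'-\zeta|}\,d\zeta'\leq C|\zeta|^{\min\{a+\delta,1\}}.
$$
After finitely many steps we obtain $S_{m+1}<\infty$, a contradiction. Since $\Psi(0)=0$, we have $m\geq1$. Multiplying $\chi$ by a constant and recalling \eqref{eq:w}, we arrive at
\begin{equation}\label{eq:order}
\phi=\chi^m(1+o(1))\quad\text{and}\quad w(x)\leq C|x||G(x)|\quad\text{as }x\to0.
\end{equation}

\textbf{Step 3: Blow-ups.} Put $G_r(x):=G(rx)/|G(r)|$, where $r>0$ is regarded as a point of $\C$. The normalised quasiconformal maps $\chi(r\,\cdot)/|\chi(r)|$ form a precompact family. By \eqref{eq:order}, every sequence $r\downarrow0$ therefore has a subsequence along which $G_r$ converges locally uniformly to a field $G_\infty$ with $\phi_\infty=\chi_\infty^m$. Here $\chi_\infty$ is a quasiconformal homeomorphism of $\C$ fixing $0$.

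On any closed disc not containing the origin, $G_r=\pm Dv_r$, with $|Dv_r|$ bounded above and below. The right-hand side of the equation for $v_r$ carries a factor $r$ in case (A). In case (B) it carries a factor $r^p$, and $v_r$ is bounded by \eqref{eq:order}. Interior $C^{1,\gamma}$ estimates followed by Schauder estimates show that $G_r\to G_\infty$ in $C^1_\loc(\R^2\setminus\{0\})$. Away from $0$, the field $G_\infty$ is thus locally the gradient of an analytic $p$-harmonic function $v_\infty$.

This gradient is locally injective, because $\chi_\infty^m$ is. It follows that $\det D^2v_\infty\neq0$. Indeed, at a zero of the determinant the equation forces $D^2v_\infty=0$. The first non-zero Taylor term of degree at least three is then harmonic after a linear change of variables. The local degree of $Dv_\infty$ would have absolute value at least two, contradicting injectivity.

Write $G_\infty=e^{t+i\theta}$ on the universal cover of $\C\setminus\{0\}$. Then $\chi_\infty^m=e^{(p-1)t-2i\theta}$, so $(t,\theta)$ is a diffeomorphism from this cover onto $\R^2$. The function $x(t,\theta)$ has period $m\pi$ in $\theta$, and winding number $-1$ over a period. It tends to $0$ uniformly as $t\to-\infty$. It grows at most exponentially as $t\to\infty$, because $\chi_\infty^{-1}$ has polynomial growth.

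Normalise the Legendre transform so that $\psi\to0$ as $t\to-\infty$. Then $\psi(t,\theta+m\pi)=(-1)^m\psi(t,\theta)$ and $L\psi=0$. Expand $\psi$ in the modes $e^{i\nu\theta}$, $\nu\in1+\frac2m\Z$. Since $\psi=o(e^t)$ as $t\to-\infty$, only the solutions $e^{s(|\nu|)t}$ with $|\nu|>1$ occur as coefficients. The growth bound leaves finitely many of them:
$$
\psi=\sum_{j=j_0}^{j_1}\mathrm{Re}\bigl(c_je^{s(\nu_j)t+i\nu_j\theta}\bigr),\qquad\nu_j:=1+\frac{2j}m,\quad j_0\geq1,\quad c_{j_0}c_{j_1}\neq0.
$$
By \eqref{eq:model}, the $j$-th term alone gives a curve which avoids the origin and has winding number $-j$. Letting $t\to-\infty$ and $t\to\infty$, we find $j_0=j_1=1$. Hence $G_\infty=\pm DY$ for a positive multiple $Y$ of a rotation of $Y_m$.

\textbf{Step 4: Uniqueness.} Step 3 applies to every sequence of radii, so $|\det DG|\geq c|G|^2/|x|^2$ near $0$. The branch $\phi^{1/m}=\chi(1+o(1))$ is therefore a local diffeomorphism on a punctured neighbourhood of $0$. It has degree one, so it is injective near $0$. Thus $G$ itself has a hodograph transform $x(t,\theta)$, with Legendre transform $\psi$ normalised as above, for all sufficiently negative $t$.

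By \eqref{eq:order} we have $|\dv V|\leq C|V|$, and so \eqref{eq:hodograph} gives $|L\psi|\leq Ce^t|x|^2$. Since $\chi^{-1}$ is H\"older continuous, $|x|\leq Ce^{\eps t}$ for some $\eps>0$.

Let $\nu:=1+2/m$ and $s:=s(\nu)$, and let $\hat\psi(t)$ be the Fourier coefficient of $e^{i\nu\theta}$ in $\psi$. By \eqref{eq:hodograph}, $\hat\psi'$ and $i\nu\hat\psi$ are the corresponding coefficients of the real and imaginary parts of $e^{t-i\theta}x$. The hodograph transform of $G_r$ is $r^{-1}x(t+\log|G(r)|,\theta)$. Step 3 therefore shows that $\hat\psi'/\hat\psi\to s$ as $t\to-\infty$, and that $|\hat\psi(t)|$ is comparable to $e^t|x(t,\theta)|$, uniformly in $\theta$. Consequently $y:=\hat\psi'/\hat\psi-s$ satisfies
$$
y'+(2s+p-2)y+y^2=O(e^{\eps t}),\qquad y\to0\text{ as }t\to-\infty.
$$
As $2s+p-2>0$, we have $|y|'\leq Ce^{\eps t}$ for very negative $t$, and hence $y=O(e^{\eps t})$. Integrating once more, $e^{-st}\hat\psi(t)$ has a limit $a_0\neq0$.

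In particular $|G(x)|$ is comparable to $|x|^{\beta_m}$. The family $r^{-\beta_m}G(r\,\cdot)$ is thus precompact, and by Step 3 each of its limits has Legendre transform $2\,\mathrm{Re}(a_0e^{st+i\nu\theta})$. So the limit is unique.
\end{proof}

Under $(\dagger)$, the proposition shows that each point of the closed set $\{G=0,\ w=0\}$ is either interior or isolated. Since $\Omega$ is connected, this set is either discrete or all of $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:plane}]
In isothermal coordinates with conformal factor $e^{2\varphi}$, Theorem \ref{thm:almost} shows that $G=Du$ satisfies $(\dagger)$(A) with $b=(2-p)D\varphi$. Each zero of $Du$ is thus isolated or interior, and the second possibility is excluded because $\Omega$ is connected and $u$ is non-constant. Proposition \ref{prop:plane} gives the asymptotics. They imply $|G|\leq C|x|^{\beta_m}$ and $|DG|\leq C|x|^{\beta_m-1}$ near a zero. As $\beta_m\geq\beta_1$, the stated H\"older continuity follows.

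For sharpness, let $u_1,u_2,u_3$ be the restrictions of $Y_1$ to its three sectors, extended by zero. We show that $u:\R^2\to T_3$ is $p$-harmonic. Put $\hat u_i:=2u_i-Y_1$ and $W_i:=|D\hat u_i|^{p-2}D\hat u_i$. The function $\hat u_i$ is $p$-harmonic off the ray separating the other two sectors, and it has a concave crease along that ray. Hence $-\dv W_i$ is a non-negative measure carried by this ray, on which $u_i=0$.

Let $u'$ be a competitor in a ball $B$. Since $u_i'\geq0$, we have $\int_BW_i\cdot D(u_i'-u_i)\geq0$. At almost every point, $|W_i|=|Du|^{p-1}$ for all $i$, and at most one $Du_i'$ is non-zero. Young's inequality therefore gives
$$
|Du'|^p\geq p\sum_iW_i\cdot Du_i'-(p-1)|Du|^p,
$$
with equality when $u'=u$. Integrating over $B$ shows that $u$ is minimising.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:OPplane} and Corollary \ref{cor:eigen}]
By Section \ref{sec:OP}, and in particular \eqref{eq:twophase}, the pair $G=Du$, $w=\sum_iu_i$ satisfies $(\dagger)$(B). For an eigenfunction $v$, which is $C^{1,\alpha}$ by \cite{DiB,Tolk}, the same is true of $G=\pm Dv$ and $w=|v|$. In both cases $w\not\equiv0$, so $\{G=0,\ w=0\}$ is discrete.

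Place the origin at a point of this set. The local functions $v$ with $|v|=w$ fit together on the universal cover of a punctured disc, and tend to zero at the origin. By Proposition \ref{prop:plane}, $r^{-1-\beta_m}v(r\,\cdot)$ converges there in $C^1_\loc$ to a non-zero multiple of a rotation of the function in \eqref{eq:model}. That function vanishes transversally on $m+2$ equally spaced rays, and nowhere else. By the implicit function theorem, $\{w=0\}$ consists near the origin of $m+2$ arcs of class $C^1$, one tangent to each ray.
\end{proof}

\section{An Application to the Thin Obstacle Problem for the $p$-Laplacian}\label{sec:thin}
Let $B_1^+:=B_1\cap\{x_n>0\}$. Suppose that $v$ minimises $\int_{B_1^+}|Dv|^p$ among functions which have the same trace on the spherical part of the boundary and are non-negative on $\{x_n=0\}$. Its free boundary is the relative boundary of $\{v=0\}$ in $B_1\cap\{x_n=0\}$. Andersson and Mikayelyan \cite{AM} established $C^{1,\alpha}$ regularity for this problem, for some $\alpha>0$. In the plane, our results identify the exponent.

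\begin{thm}
Let $n=2$. Then $Dv$ is H\"older continuous with exponent $\min\{1,\beta_1\}$ in $B_{1/2}^+$, and the free boundary is discrete. This exponent is sharp.
\end{thm}
\begin{proof}
Extend $v$ evenly to $B_1$, and define a map into $T_3$ by
$$
u:=\bigl(v_-\mathbf 1_{\{x_2>0\}},\ v_-\mathbf 1_{\{x_2<0\}},\ v_+\bigr).
$$
Let $u'$ be its competitor of least energy in $B_1$. By uniqueness, $u'$ is unchanged when we reflect in $\{x_2=0\}$ and exchange the first two legs. The traces of $u_1'$ and $u_2'$ on that line therefore agree, and they vanish because $\min\{u_1',u_2'\}=0$. So $u_3'-u_1'-u_2'$ is admissible in the thin obstacle problem, and its energy on $B_1^+$ is half that of $u'$. It follows that $u=u'$, and $u$ is $p$-harmonic.

We may assume that $u$ is non-constant, so that Theorem \ref{thm:plane} applies. On a convex set, a continuous selection of a H\"older continuous two-valued field is H\"older continuous with the same exponent. This proves the first claim.

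Suppose $x_0\in\{x_2=0\}$, $v(x_0)=0$ and $Du(x_0)\neq0$. Then exactly two phases are present near $x_0$, and by symmetry they are the first two. Hence $v=0$ on $\{x_2=0\}$ near $x_0$. The free boundary is thus contained in the discrete set $\{Du=0\}$.

Finally, consider the minimiser built from $Y_1$ in Section \ref{sec:plane}, rotated so that the ray between its first two sectors lies in $\{x_2=0\}$. It arises by the construction above from $v=\hat u_3$. Every admissible function with the same boundary values gives a competitor in the same way, so $\hat u_3$ solves the thin obstacle problem. It is homogeneous of degree $1+\beta_1$.
\end{proof}

\appendix
\section{Properties of Tree-Valued Sobolev Maps}\label{app:tree}
Only countably many maps are involved in each argument below. Replacing $T$ by a closed subtree, we may assume that it is separable. We use repeatedly that two Sobolev functions have the same gradient almost everywhere on the set where they agree.

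\subsection{Proof of Lemma \ref{lem:tree}}
(1) Let $\pi$ be the nearest point projection onto $[q,q']$, and put $a:=d(q,\pi u)$ and $b:=d(u,\pi u)$. Then
$$
d(u,q)=b+a,\qquad d(u,q')=b-a+d(q,q'),
$$
so $a$ and $b$ are Sobolev functions. We have $Db=0$ almost everywhere on $\{b=0\}$. The set $T\setminus[q,q']$ has countably many components, and $\pi$ is constant on each. Thus $a$ takes countably many values on $\{b>0\}$, and $Da=0$ almost everywhere there. The claim follows.

(2) Put $\delta:=d(u,u')$. This is the supremum of $|d(u,q)-d(u',q)|$ over a countable dense set of points $q$, so $\delta\in W^{1,p}$. In a tree,
$$
d(\bar u,q)=\max\{d(u,q),d(u',q)\}-\delta/2,
$$
and hence $\bar u\in W^{1,p}(\Omega;T)$. On $\{\delta=0\}$ the three maps agree, and we take $\xi=\xi'$.

There is a countable subset of $T$ which meets every non-degenerate segment: take the points at rational parameters on the segments joining the points of a countable dense set. So $\{\delta>0\}$ is covered by countably many sets of the form $\{q\in[u,\bar u]\}$. On such a set,
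$$
\delta=d(u,q)+d(u',q),\qquad d(\bar u,q)=\tfrac12\bigl(d(u',q)-d(u,q)\bigr).
$$
We take $\xi:=-D(d(u,q))$ and $\xi':=D(d(u',q))$ there.\qed

\subsection{Proof of Lemma \ref{lem:replace}}
Let $E_0$ be the infimum of the energies of competitors for $u$. The midpoint of two competitors $u',u''$ is again a competitor. By Lemma \ref{lem:tree} and \eqref{eq:convex},
\begin{equation}\label{eq:pair}
c\int_B|h(\xi')-h(\xi'')|^2\leq\frac12\int_B|Du'|^p+\frac12\int_B|Du''|^p-E_0,
\end{equation}
where $Du'=\pm\xi'$, $Du''=\pm\xi''$ and $D(d(u',u''))=\xi''-\xi'$.

Let $(u_j)$ be a minimising sequence. By \eqref{eq:pair}, together with H\"older's inequality if $p<2$, we have $D(d(u_j,u_l))\to0$ in $L^p$ as $j,l\to\infty$. By the Poincar\'e inequality and the completeness of $T$, the sequence converges in $L^p$ to a map $u'$. The functions $d(u_j,q)$ and $d(u_j,u)$ converge weakly in $W^{1,p}$, and any weak limit of $|Du_j|$ majorises all the gradients of the functions $d(u',q)$. Thus $u'$ is a competitor, and its energy is $E_0$.

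Uniqueness follows from \eqref{eq:pair}. Taking $u''=u$ there gives \eqref{eq:replace}.\qed

\begin{thebibliography}{99}
\bibitem{Alper} O. Alper, On the singular set of free interface in an optimal partition problem, \emph{Comm. Pure Appl. Math.} \textbf{73} (2020).
\bibitem{AM} J. Andersson and H. Mikayelyan, $C^{1,\alpha}$ regularity for solutions to the $p$-harmonic thin obstacle problem, \emph{Int. Math. Res. Not.} (2011).
\bibitem{Ar} G. Aronsson, Construction of singular solutions to the $p$-harmonic equation and its limit equation for $p=\infty$, \emph{Manuscripta Math.} \textbf{56} (1986).
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.
\bibitem{BI} B. Bojarski and T. Iwaniec, $p$-harmonic equation and quasiregular mappings, \emph{Banach Center Publ.} \textbf{19} (1987).
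\bibitem{CL07} L. Caffarelli and F.-H. Lin, An optimal partition problem for eigenvalues, \emph{J. Sci. Comput.} \textbf{31} (2007).
\bibitem{CL08} L. Caffarelli and F.-H. Lin, Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries, \emph{J. Amer. Math. Soc.} \textbf{21} (2008).
\bibitem{CM} A. Cianchi and V. Maz'ya, Second-order two-sided estimates in nonlinear elliptic problems, \emph{Arch. Ration. Mech. Anal.} \textbf{229} (2018).
\bibitem{CTV} M. Conti, S. Terracini and G. Verzini, An optimal partition problem related to nonlinear eigenvalues, \emph{J. Funct. Anal.} \textbf{198} (2003).
\bibitem{Dees} B. Dees, Rectifiability of the singular set of harmonic maps into buildings, \emph{J. Geom. Anal.} \textbf{32} (2022).
\bibitem{DiB} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} \textbf{7} (1983).
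\bibitem{DR} P. Dr\'abek and S. Robinson, On the generalization of the Courant nodal domain theorem, \emph{J. Differential Equations} \textbf{181} (2002).
\bibitem{Ev} L. C. Evans, A new proof of local $C^{1,\alpha}$ regularity for solutions of certain degenerate elliptic p.d.e., \emph{J. Differential Equations} \textbf{45} (1982).
\bibitem{EG} L. C. Evans and R. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.
\bibitem{GS} M. Gromov and R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} \textbf{76} (1992).
\bibitem{GX} C.-Y. Guo and C.-L. Xiang, Regularity of $p$-harmonic mappings into NPC spaces, \emph{Acta Math. Sci.} \textbf{41} (2021).
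\bibitem{HW} P. Hartman and A. Wintner, On the local behavior of solutions of non-parabolic partial differential equations, \emph{Amer. J. Math.} \textbf{75} (1953).
\bibitem{IM} T. Iwaniec and J. Manfredi, Regularity of $p$-harmonic functions on the plane, \emph{Rev. Mat. Iberoamericana} \textbf{5} (1989).
\bibitem{KS} N. Korevaar and R. Schoen, Sobolev spaces and harmonic maps for metric space targets, \emph{Comm. Anal. Geom.} \textbf{1} (1993).
\bibitem{Lind} P. Lindqvist, On the equation $\dv(|\nabla u|^{p-2}\nabla u)+\lambda|u|^{p-2}u=0$, \emph{Proc. Amer. Math. Soc.} \textbf{109} (1990); addendum, \textbf{116} (1992).
\bibitem{Lu1} M. Luchese, Perturbative Schauder estimates for $Q$-valued quasilinear elliptic systems and a sharp dimension bound for branch sets of stationary graphs, arXiv:2609.12950 (2026).
\bibitem{Lu2} M. Luchese, $C^{1,\alpha}$ regularity of $W^{2,2}$ $Q$-valued maps with small Laplacian, arXiv:2611.17317 (2026).
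\bibitem{MS} O. Martio and J. Sarvas, Injectivity theorems in plane and space, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} \textbf{4} (1979).
\bibitem{OV} R. Ognibene and B. Velichkov, Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems, arXiv:2412.00781 (2024).
\bibitem{Re} Yu. G. Reshetnyak, Sobolev-type classes of functions with values in a metric space, \emph{Siberian Math. J.} \textbf{38} (1997).
\bibitem{Sav} G. Savar\'e, Regularity results for elliptic equations in Lipschitz domains, \emph{J. Funct. Anal.} \textbf{152} (1998).
\bibitem{St} S. Stanbury, Regularity of $Q$-valued $C^1$ harmonic functions with applications to stable minimal hypersurfaces, arXiv:2611.14409 (2026).
\bibitem{Sun} X. Sun, Regularity of harmonic maps to trees, \emph{Amer. J. Math.} \textbf{125} (2003).
\bibitem{TT} H. Tavares and S. Terracini, Regularity of the nodal set of segregated critical configurations under a weak reflection law, \emph{Calc. Var. Partial Differential Equations} \textbf{45} (2012).
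\bibitem{Tolk} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, \emph{J. Differential Equations} \textbf{51} (1984).
\bibitem{Ur} N. Ural'tseva, Degenerate quasilinear elliptic systems, \emph{Zap. Nauchn. Sem. LOMI} \textbf{7} (1968).
\bibitem{Va} J. L. V\'azquez, A strong maximum principle for some quasilinear elliptic equations, \emph{Appl. Math. Optim.} \textbf{12} (1984).
\end{thebibliography}
\end{document}
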